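\documentclass{amsart}
\usepackage[body={6in,9in}]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Nm}{\mathbf{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Descent on Erd\H{o}s--Selfridge curves over number fields}
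\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a number field $K$ and an exponent $e\ge2$. We show that for large $N$
the equation $y^e=(x+1)\cdots(x+N)$ has no solutions in $K$ with $y\ne0$,
except when $e=2$ and $x$ is a half-integer between $-N$ and $-1$. The proof
also covers coprime arithmetic progressions of algebraic integers. For each
fixed exponent, it thus extends a conjecture of Erd\H{o}s, recently proved
over $\QQ$, to all number fields. We also give sharp estimates, uniform in
$x\in K$, for the degree of the field generated by points above
$x+1,\dots,x+N$ on a cover of the projective line.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the set of points, over a given number field $K$, of the
\emph{Erd\H{o}s--Selfridge curve}
\begin{equation}\label{eq:ES}
 y^e=(x+1)(x+2)\cdots(x+N).
\end{equation}
Points with $y=0$ and points at infinity are regarded as trivial. If the
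genus is at least $2$, then Faltings's theorem \cite{Fa} leaves only finitely
many others. One expects that for large $N$ there are none, apart from some
that come from the symmetry of the right hand side.

Much is known for $K=\QQ$. Erd\H{o}s and Selfridge \cite{ES} dealt with
integral $x$. Erd\H{o}s conjectured that the product of sufficiently many
consecutive terms of a coprime progression of positive integers is never a
perfect power, and Sander \cite{Sa} made a related conjecture on the rational
points of \eqref{eq:ES}. For large $N$, Bennett and Siksek \cite{BeSi}
excluded prime exponents $e>\exp(10^N)$. Pratt \cite{Pr1,Pr2} settled the
range $e\le(\log\log N)^{1/5}$, and Xu \cite{Xu} has now settled all
exponents.

We prove the corresponding statement over every number field, with the
exponent fixed: \emph{if $N\ge N_0(K,e)$, then a non-trivial $K$-rational
point of \eqref{eq:ES} has $e=2$, $x\in\frac12+\ZZ$ and $-N<x<-1$}
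(Theorem~\ref{thm:ES}). We do not obtain a threshold independent of $e$, as
Xu does over $\QQ$. The underlying result is Theorem~\ref{thm:main}. It says
that, unless $x$ is a rational number of small height, a positive proportion
of the terms $x+i$ contain a prime of residue characteristic greater than $N$
to a power not divisible by $e$. Over $\QQ$, the theorems of Pratt and Xu
provide on the order of $N/\log N$ such terms.

The arguments over $\QQ$ rest on an observation of Erd\H{o}s. Let $r_i$ be
the product of the primes $p\le N$ that occur in the numerator of $x+i$. Each
$p$ occurs for at most one residue class of $i$, so the mean of $\log r_i$ is
at most $\log N+O(1)$. The coefficient $1$ is essential, and the bound is
false over number fields. An element $x$ of a quadratic field can be
congruent to a rational integer modulo every inert prime up to $N$, while
each split prime accounts for two residue classes. The mean is then about
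$\frac32\log N$. Since the height of $x$ is unrestricted, nothing excludes
this at the outset.

We exclude it by a descent. Suppose that in almost all terms the large primes
occur only to powers divisible by $e$. We then proceed as follows.
\begin{enumerate}
\item Lift $x+i$ to an auxiliary cover of $\PP^1$ with alternating monodromy.
The fibre generates a field whose discriminant is bounded by a power of $N$.
\item Show that a congruence between $x$ and a rational integer, modulo a
prime of higher degree, restricts the Frobenius class in each of these
fields.
\item Compare this with the Chebotarev theorem for almost all fields, due to
Lemke Oliver and Smith \cite{LOS}. This restores the coefficient $1$.
\item Pass to subprogressions. This produces more points on a small family of
curves than the uniform bound of Dimitrov, Gao and Habegger \cite{DGH}
permits.
\end{enumerate}
Covers with prescribed ramification were used as in step (1) by Darmon and
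Granville \cite{DG}. Eliminating twists by local conditions at primes of good
reduction is a technique of explicit descent, see \cite{BrSt}. Step (4)
follows the counting arguments of \cite{Pr1,Pr2} and \cite[Section~2]{Xu},
which build on ideas of Erd\H{o}s and of Bombieri, Granville and Pintz
\cite{BGP}. The new part is the use of steps (1)--(3) to control the small
primes.

Theorem~\ref{thm:main} also applies to an arbitrary cover $X\to\PP^1$ of
degree at least $2$. Choose a point $P_i$ above each $x+i$. For $K=\QQ$ and
$x=0$, Dvornicich and Zannier \cite{DZ1} proved that
$\log[K(P_1,\dots,P_N):K]\gg N/\log N$. Schinzel conjectured the bound
$\gg N$ for all covers except the abelian ones with rational branch points.
See \cite{DZ1,DZ2} for special cases, \cite{BL} for the number of distinct
fields, and \cite{HO} for results under the $abc$ conjecture. We ask what
happens in an arbitrary short interval. Theorem~\ref{thm:fibres} gives the
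order of magnitude of this logarithm for every cover, uniformly in $x\in K$.
Schinzel's statement is contained in the case $x=0$.

Section~\ref{sec:def} states the main theorem, and Section~\ref{sec:count}
collects the bounds on rational points that we need. Steps (1) and (2) are
carried out in Section~\ref{sec:cover}, step (3) in Section~\ref{sec:small}
and step (4) in Section~\ref{sec:proof}. The two applications occupy
Sections~\ref{sec:ES} and~\ref{sec:fibres}.

\section{Definition of marked indices}\label{sec:def}

Let $K$ be a number field, $\ell$ a prime number, $\xi\in K$ and $N\ge3$. An
\emph{index} is an integer $i$ with $1\le i\le N$. A prime of $K$ is
\emph{large} if its residue characteristic exceeds $N$, and \emph{small}
otherwise. If $\fp$ is large and $\ord_\fp(\xi+i)>0$, then
$\ord_\fp(\xi+j)=0$ for all other indices $j$.

\begin{definition}
Let $i$ be an index with $\xi+i\neq0$. We call $i$ \emph{marked} if
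$\ord_\fp(\xi+i)$ is positive and prime to $\ell$ for some large prime $\fp$.
Otherwise we call $i$ \emph{plain}.
\end{definition}

If $\xi=a/b$ is rational, in lowest terms with $b>0$, we put
\[ h_N(\xi)=\log\max\{b,\,|a|/N\}. \]
If $\xi\notin\QQ$, we put $h_N(\xi)=\infty$.

\begin{theorem}\label{thm:main}
Given $K$, $\ell$ and $0<\varepsilon\le1$, there are $c>0$ and $N_0$ with the
following property. If $N\ge N_0$, $\xi\in K$ and
$h_N(\xi)\ge\varepsilon\log N$, then at least $cN$ indices are marked.
\end{theorem}

The next lemma covers the remaining $\xi$. It also shows that the condition
on $h_N(\xi)$ cannot be dropped.

\begin{lemma}\label{lem:elem}
There is an absolute constant $C$ such that, if
$h=h_N(\xi)\le\frac1{100}\log N$, then the number of marked indices lies
between $(h-C)N/(2\log N)$ and $(2h+C)N/\log N$. It equals the number of
rational primes $p>N$ that occur in some non-zero $\xi+i$.
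\end{lemma}

\begin{proof}
Write $\xi=a/b$ and $M=\max\{|a|,bN\}=N\exp(h)$. Let $\Pi$ be the product of
the non-zero numbers $|a+ib|$. Each factor is at most $2M<N^2$. So it contains
at most one prime $p>N$, and to the first power. This gives the last
assertion, provided that such primes are unramified in $K$. We assume this
here and whenever the lemma is used; it holds once $N$ is large in terms of
$K$.

If $|a|\ge2bN$, every factor is at least $M/2$. Otherwise $M<2bN$, and the
spacing of the terms gives $\Pi\ge(b/2)^{N-1}(N-1)!$. In both cases
$\log\Pi=N\log N+Nh+O(N)$. For $p\le N$ with $p\nmid b$ we have
$\ord_p\Pi=N/p+O(N/p^2+\log N/\log p)$. The small primes therefore contribute
\[ N\log N-N\sum_{p\mid b}\frac{\log p}{p}+O(N) \]
to $\log\Pi$. The sum over $p\mid b$ lies in $[0,h]$. Hence the large primes
contribute between $Nh-O(N)$ and $2Nh+O(N)$, and each of them contributes
between $\log N$ and $2\log N$.
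\end{proof}

We prove Theorem~\ref{thm:main} by contradiction. The following conventions
hold until the end of Section~\ref{sec:proof}. A fixed finite extension of
$K$ does not change the marked indices when $N$ is large. So we assume that
$K$ contains the $\ell$-th roots of unity and is Galois over $\QQ$, with group
$G$ of order $d$. We suppose given a sequence of pairs $(\xi,N)$ with
\begin{equation}\label{eq:assume}
 N\to\infty,\qquad h_N(\xi)\ge\varepsilon\log N,\qquad
 \#\{\text{marked indices}\}=o(N).
\end{equation}
The notation $o(\cdot)$ refers to this sequence.

Let $r_i$ be the product of the rational primes $p\le N$ such that
$\ord_\fP(\xi+i)>0$ for some prime $\fP\mid p$ of $K$. The indices with
$p\mid r_i$ lie in at most $d$ classes modulo $p$, so
\begin{equation}\label{eq:trivial}
 \sum_i\log r_i\le dN\log N+O(N).
\end{equation}
The \emph{weight} of a set of primes is the sum of $(\log p)/p$ over its
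members, $p$ denoting the residue characteristic. A set of $k\ge2$ rational
primes has weight $O(\log k)$. By Mertens's theorem, the primes of degree one
and norm at most $z$ in a fixed number field have weight $\log z+O(1)$.

\section{Bounding rational points along a progression}\label{sec:count}

We need Hilbert's irreducibility theorem in a form that allows an arbitrary
denominator. Recall that a subset of a number field $L$ is \emph{thin} if,
up to finitely many elements, it lies in a finite union of sets $\psi(W(L))$,
where $W$ is a geometrically irreducible curve and $\psi:W\to\PP^1$ has degree
at least $2$. The points at which the Galois group of a given cover
specializes to a proper subgroup form a thin set \cite[Chapter~3]{Se}.

\begin{lemma}\label{lem:thin}
Let $T\subset L$ be thin. Then the number of indices with $\xi+i\in T$ is
$o(N)$ as $N\to\infty$, uniformly in $\xi\in L$.
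\end{lemma}

\begin{proof}
We may assume that $T=\psi(W(L))\cap L$, where $W$ is smooth and projective
and $\deg\psi=k\ge2$. Then $\psi$ has a finite branch point $\beta$. Let
$s_0,\dots,s_{2k}$ be distinct integers, and form the normalized fibre product
of the maps $\psi-s_j$. A geometric component of degree $D$ over $\PP^1$ has
at most $D(1-1/k)$ points above each $\beta-s_j$. Its genus $g$ therefore
satisfies $2g-2\ge-2D+(2k+1)D/k>0$. By Faltings's theorem, only finitely many
$t\in L$ have $t+s_j\in T$ for all $j$.

Cut the indices into blocks of length $B$. All but $O_B(1)$ blocks contain at
most $2k$ indices with $\xi+i\in T$. The total is at most $2kN/B+O_B(1)$, and
$B$ is arbitrary.
\end{proof}

For cyclic covers we need a quantitative bound. By \cite[Theorem~1.1]{DGH},
a curve of genus $g\ge2$ over $K$ whose Jacobian has Mordell--Weil rank $\rho$
has at most $c(g,d)^{1+\rho}$ rational points.

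\begin{lemma}\label{lem:six}
Let $s_0,\dots,s_5$ be distinct integers and $w$ a positive integer, all at
most $B$ in absolute value. Consider the $t\in K\setminus\{-s_0,\dots,-s_5\}$
such that, for every prime $\fp\nmid w$, the class of $\ord_\fp(t+s_j)$ modulo
$\ell$ is independent of $j$. For every $\theta>0$, their number is
$O_{K,\ell,\theta}(B^\theta)$.
\end{lemma}

\begin{proof}
Let $S$ be the set of primes of $K$ dividing $\ell w\prod_{j<k}(s_j-s_k)$.
Let $K(S,\ell)\subset K^*/K^{*\ell}$ consist of the classes whose valuations
outside $S$ are divisible by $\ell$. Its dimension over $\FF_\ell$ is
$\#S+O(1)$. Each $t$ lifts to a $K$-rational point of one of the curves
\[
 \delta y^\ell=\frac{(t+s_0)(t+s_1)(t+s_2)}{(t+s_3)(t+s_4)(t+s_5)},
 \qquad\delta\in K(S,\ell).
\]
Such a curve has genus $2\ell-2\ge2$ and good reduction outside $S$. A
primitive $\ell$-th root of unity $\zeta$ acts on its Jacobian $J$. The kernel
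of $1-\zeta$ has order $\ell^4$ and is generated by differences of the six
ramification points, so it is $K$-rational. Descent by $1-\zeta$ thus embeds
$J(K)/(1-\zeta)J(K)$ in $K(S,\ell)^4$; see \cite{PS}. Hence the rank is
$O(\#S)$, and there are at most $\exp(O(\#S))$ values of $t$ in all. Finally,
$\#S=o(\log B)$ as $B\to\infty$.
\end{proof}

If $i$ is plain and $m\mid r_i$, we define the \emph{$m$-label} of $i$ to
consist of the class of $i$ modulo $m$ and the classes of $\ord_\fp(\xi+i)$
modulo $\ell$ for all $\fp\mid m$. For a given $m\le N$ there are at most
$(d\ell^d)^{\omega(m)}=N^{o(1)}$ labels.

Suppose that six plain indices $i_0<\dots<i_5$ have the same $m$-label. Then
\begin{equation}\label{eq:point}
 t=\frac{\xi+i_0}{m},\qquad s_j=\frac{i_j-i_0}{m},\qquad
 w=\prod_{j=0}^5\frac{r_{i_j}}{m}
\end{equation}
satisfy the valuation condition in Lemma~\ref{lem:six}. Indeed,
$t+s_j=(\xi+i_j)/m$. At primes dividing $m$ the condition is part of the
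label. At a prime $\fp\nmid mw$, small or large, every $\ord_\fp(\xi+i_j)$ is
congruent to $\min\{0,\ord_\fp\xi\}$ modulo $\ell$.

\begin{prop}\label{prop:lower}
For fixed $\eta>0$, only $o(N)$ plain indices have $r_i\le N^{1-\eta}$.
\end{prop}

\begin{proof}
(Compare \cite{BGP} and \cite[Lemma~2.1]{Xu}.) Put
$B=\lceil N^{\eta/10}\rceil$. Fix $m\le N^{1-\eta}$ and an $m$-label, and
consider the plain indices with $r_i=m$ and this label. They lie in one class
modulo $m$, which we cut into blocks of $B$ consecutive members. A block
containing six of them gives a number $t$ as in \eqref{eq:point}, with $w=1$
and $0=s_0<\dots<s_5<B$. Different blocks give different $t$. By
Lemma~\ref{lem:six} there are $O(B^6)$ such blocks. So the number of indices
in question is $O(B^7+N/(mB))=O(N/(mB))$. Summing over labels and over $m$
gives $N^{1+o(1)}/B=o(N)$.
\end{proof}

\section{Local conditions on an auxiliary cover}\label{sec:cover}

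We write $G_L$ for the absolute Galois group of a number field $L$.
Ramification in the fibres of a cover is described by the following result.

\begin{theorem}[\cite{Be}; see also \cite{Co}]\label{thm:beck}
Let $W\to\PP^1$ be a geometrically connected Galois cover over a number field
$L$, with group $\Gamma$ and with $L$-rational branch points. For each branch
point $\alpha$, let $\gamma_\alpha$ generate an inertia group above $\alpha$.
For all primes $\fp$ outside a finite set, and all $t\in L$ that are not
branch points, the specialization $G_L\to\Gamma$ at $t$ has these properties.
\begin{itemize}
\item It is unramified at $\fp$ if $t$ does not reduce to a branch point.
\item If $\ord_\fp(t-\alpha)=j>0$ for a finite branch point $\alpha$, then it
maps inertia at $\fp$ onto a conjugate of $\langle\gamma_\alpha^j\rangle$.
\end{itemize}
\end{theorem}

Put $n=\max\{d^2+2,4\ell\}\ge8$. The group $A_n$ is simple, its automorphism
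group is $S_n$, and its centralizer in $S_n$ is trivial. This has the
following standard consequence, by Goursat's lemma.
\begin{itemize}
\item[($*$)] Let a group act on finitely many sets of size $n$, on each of
them as the alternating group. Then its image is a direct product of copies
of $A_n$, one for each isomorphism class of these sets. An equivariant
bijection between two of the sets is unique if it exists.
\end{itemize}

The products of two disjoint $\ell$-cycles generate $A_n$. So there are
generators $\gamma_0,\dots,\gamma_\kappa$ of $A_n$ with product $1$, where
$\gamma_0$ is a product of four disjoint $\ell$-cycles and each of the others
is a product of two. Riemann's existence theorem gives a connected cover of
$\PP^1_{\overline\QQ}$ of degree $n$ with local monodromy $\gamma_j$ at $-j$
and no other ramification. It has no automorphisms, so it has a model over its
field of moduli. Regard this model as a curve over $\QQ$, and call the
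resulting cover $Z\to\PP^1_\QQ$.

The geometric components $Y$ of $Z$ are pairwise non-isomorphic covers with
the same ramification data, and $G_\QQ$ permutes them. By ($*$), the geometric
monodromy group of $Z$ is $\prod_YA_n$. Fix a finite Galois extension $K_1$ of
$\QQ$, containing $K$, over which this is also the arithmetic monodromy group.
Fix a finite set $S$ of rational primes containing those ramified in $K_1$.
We take $S$ so large that Theorem~\ref{thm:beck} applies outside $S$ to the
Galois closure of $Z$ over $K_1$, and that $Z$ extends to a finite \'etale
cover of $\PP^1\setminus\{0,\dots,-\kappa\}$ over $\ZZ[1/S]$.

\begin{definition}
An index $i\le N-\kappa$ is \emph{regular} if $i,\dots,i+\kappa$ are plain
and $G_{K_1}$ acts on the fibre $Z_{\xi+i}$ through the full group
$\prod_YA_n$.
\end{definition}

By \eqref{eq:assume} and Lemma~\ref{lem:thin}, all but $o(N)$ indices are
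regular. Let $i$ be regular. A \emph{sheet} is a fibre $Y_t$, where $Y$ is a
component and $t$ is a conjugate of $\xi+i$. An element $g\in G_\QQ$ maps
$Y_t$ bijectively to $(gY)_{gt}$. Let $E_i$ be the field generated over $K_1$
by the points of all sheets. It is Galois over $\QQ$, of degree at most a
constant $\Delta=\Delta(K,\ell)$. Every $\gamma_j$ has order $\ell$ and
$\infty$ is not a branch point. So Theorem~\ref{thm:beck} shows that
\begin{equation}\label{eq:unram}
 E_i\text{ is unramified at every prime }p\notin S\text{ with }
 p\nmid r_i\cdots r_{i+\kappa}.
\end{equation}

Now fix $\sigma\in G$ and let $F\subset K$ be its fixed field.

\begin{definition}
An element $g\in G_F$ is \emph{$i$-degenerate} if $g|_K=\sigma$ and the
following holds for every component $Y$. If $m$ is the length of the $g$-orbit
of $Y$, then $g^{md}$ has the same cycle type on all the sheets
\begin{equation}\label{eq:sheets}
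 (g^aY)_{\sigma^b\xi+i},\qquad a,b\in\ZZ,
\end{equation}
and this is the cycle type of a $d$-th power in $S_n$.
\end{definition}

Note that $g^{md}$ does stabilize these sheets. The condition depends only on
the conjugacy class of $g$ in $\Gal(E_i/F)$.

Let $\cP_\sigma$ be the set of small primes $\fP$ of $K$, not above $S$, that
have Frobenius $\sigma$ and modulo which $\xi$ is congruent to a rational
integer. Each such $\fP$ is the only prime above a prime $\fp$ of $F$ of
degree one.

\begin{lemma}\label{lem:frob}
Let $\fP\in\cP_\sigma$ lie above $\fp$ and $p$. If
$p\nmid r_i\cdots r_{i+\kappa}$, then $\Frob_\fp$ is $i$-degenerate.
\end{lemma}

\begin{proof}
Let $g$ be a Frobenius element at a place of $\overline\QQ$ above $\fP$. All
the numbers $\sigma^b\xi+i$ reduce to the same $\bar t\in\FF_p$, which is not
a branch point. Reduction maps each $Y_{\sigma^b\xi+i}$ bijectively onto the
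fibre $\overline Y_{\bar t}$ of the reduction of $Y$, and it carries $g$ to
the Frobenius map $\varphi$. So on each sheet \eqref{eq:sheets}, the element
$g^{md}$ has the cycle type of $\varphi^{md}$ on
$\varphi^a(\overline Y_{\bar t})$. This is the cycle type of the $d$-th power
of the permutation $\varphi^m$ of $\overline Y_{\bar t}$.
\end{proof}

Next we give a criterion for degeneracy to be a real restriction. Let $\cQ_i$
be the set of primes of $K$ at which the order of $\xi+i$ is positive and
prime to $\ell$. For a rational prime $q\notin S$, let $V_q$ be the closed
subgroup of $G_\QQ$ generated by all inertia groups above $q$. It is normal in
$G_\QQ$ and contained in $G_{K_1}$.

\begin{lemma}\label{lem:coset}
Let $i$ be regular, and let $\fQ$ be a prime of $K$ above $q\notin S$ with
$\fQ\in\cQ_i$ and $\sigma\fQ\notin\cQ_i$. Then every coset of $V_q$ in $G_F$
contains an element that is not $i$-degenerate.
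\end{lemma}

\begin{proof}
Inertia above $\fQ$ acts non-trivially on every sheet over $\xi+i$. The image
of $V_q$ on $Z_{\xi+i}$ is normal in $\prod_YA_n$, so it is the whole product.
By conjugation, the same holds over each conjugate of $\xi+i$. Thus ($*$)
applies to the action of $V_q$ on the sheets. Call the isomorphism class of a
sheet as a $V_q$-set its \emph{type}. Distinct sheets over the same point have
distinct types.

An inertia group above $\sigma\fQ$ has four orbits of length $\ell$ on each
sheet over $\sigma\xi+i$. Since $\sigma\fQ\notin\cQ_i$, it has either two such
orbits or none on each sheet over $\xi+i$. So no type occurs over both points.

Let $g\in G_F$. We may assume that $g|_K=\sigma$. Fix a component $Y$, and let
$m$ be the length of its orbit; this length is the same for all elements of
$gV_q$. We have shown that at least $2m$ types occur among the sheets
\eqref{eq:sheets}. By ($*$), the sheets of a given type $\tau$ are canonically
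identified with one set $\Omega_\tau$. Since $g$ normalizes $V_q$, it permutes
the types and induces bijections $\Omega_\tau\to\Omega_{g\tau}$.

Let $\tau$ be the type of $Y_{\xi+i}$, let $k$ be the length of its $g$-orbit,
and let $\gamma$ be the permutation $g^k$ of $\Omega_\tau$. Then $k\mid md$,
and $g^{md}$ acts on $Y_{\xi+i}$ as $\gamma^f$, where $f=md/k$. The element
$g^{kd}$ fixes both $\tau$ and $\xi$, hence also $Y$. So $m\mid kd$ and
$f\le d^2$.

Replace $g$ by $gv$, where $v\in V_q$ acts trivially on all types other than
$\tau$. This replaces $\gamma$ by $\gamma v$ and has no effect on the types
outside the orbit of $\tau$. So we can make $\gamma$ any permutation of the
given sign. There are two cases.

Suppose that the types in \eqref{eq:sheets} form at least two orbits. If
$\gamma$ is the identity or a transposition, then $\gamma^f$ moves at most two
points. If $\gamma$ is a cycle of length $n$ or $n-1$, then $\gamma^f$ moves
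at least $n-1$ points, because $f<n-1$. Both options are available for either
sign. One of them gives a cycle type different from that on another orbit.

Suppose that they form one orbit. Then $k\ge2m$, so $f<d$, and some prime $p$
has $j:=\ord_pf<\ord_pd$. We have $p^{j+2}\le d^2\le n-2$. Take for $\gamma$ a
cycle of length $p^{j+2}$, times a disjoint transposition if the sign requires
it. Then $\gamma^f$ has exactly $p^j$ cycles of length $p^2$. On the other
hand, the $d$-th power of a cycle of length $l$ consists of $\gcd(l,d)$ cycles
of length $l/\gcd(l,d)$. If this length is $p^2$, then $p^{j+1}$ divides
$\gcd(l,d)$. Hence $\gamma^f$ is not a $d$-th power.
\end{proof}

\section{Bounding the contribution of the small primes}\label{sec:small}

The discriminant of $E_i$ can be a large power of $N$, while the primes in
$\cP_\sigma$ have residue characteristic at most $N$. In this range the
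Chebotarev theorem is known for almost all fields. We use the following weak
form of the averaged Chebotarev theorem of Lemke Oliver and Smith.

\begin{theorem}[\cite{LOS}]\label{thm:LOS}
Fix a number field $F$ and positive numbers $D$, $A$, $\theta$, and let $N$ be
sufficiently large. Consider the Galois extensions $E/F$ with $1<[E:F]\le D$
and absolute discriminant at most $N^A$. All but at most $N^\theta$ of them
satisfy
\[
 \Bigl|\sum_{\Nm\fp\le z}\chi(\Frob_\fp)\Bigr|\le\theta\,\frac{z}{\log z}
\]
for every faithful irreducible character $\chi$ of $\Gal(E/F)$ and every
$z\ge N^\theta$. The sum is over the primes of $F$ that are unramified in $E$.
\end{theorem}

\begin{lemma}\label{lem:stable}
Fix $\eta>0$ and $A_0\ge1$. Let $I$ be the set of regular indices with
$r_i,\dots,r_{i+\kappa}\le N^{A_0}$. For large $N$ the following holds. If
$\cP_\sigma$ has weight at least $\eta\log N$, then there is a set
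$\cE_\sigma$ of at most $N^\eta$ rational primes such that
$\sigma\fQ\in\cQ_i$ for all $i\in I$ and all $\fQ\in\cQ_i$ not above
$\cE_\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:unram} and Hensel's bound for the different, there is an $A$
such that all subfields of $E_iE_j$, for $i,j\in I$, have discriminant at most
$N^A$. Fix an integer $R>2\Delta^2/\eta$ and a small $\theta\in(0,\eta/2)$, to
be specified below. Apply Theorem~\ref{thm:LOS} with $D=\Delta^2$.

We build $\cE_\sigma$ in steps. Initially it consists of $S$ and the rational
primes that ramify in one of the exceptional fields. If some $i\in I$ and some
$\fQ$ above $q\notin\cE_\sigma$ violate the conclusion, we record $(i,q)$, add
the prime factors of $r_i\cdots r_{i+\kappa}$ to $\cE_\sigma$, and repeat. If
this stops within $R$ steps, then $\#\cE_\sigma=O(N^\theta\log N)$ and we are
done. So suppose that it yields pairs $(i_1,q_1),\dots,(i_R,q_R)$.

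Let $\Psi_k$ be the indicator function of the $i_k$-degenerate elements, minus
its average over cosets of $V_{q_k}$. This is a class function on
$\Gal(E_{i_k}/F)$ with $|\Psi_k|\le1$. By Lemma~\ref{lem:coset}, it is at
least $1/\Delta$ on every $i_k$-degenerate element.

Let $j<k$. By construction, $q_k$ is unramified in $E_{i_j}$. So
$\Psi_j\Psi_k$ has average zero on each coset of $V_{q_k}$. It is therefore a
linear combination of at most $\Delta^2$ irreducible characters $\chi$ of
$\Gal(E_{i_j}E_{i_k}/F)$ whose kernels do not contain the image of $V_{q_k}$,
with coefficients at most $1$ in absolute value. Each such $\chi$ is a
faithful character of an extension of $F$ that is ramified above $q_k$. That
extension is non-trivial, and it is not exceptional. Estimating trivially
below $N^\theta$ and by partial summation above, we find
\[
 \sideset{}{'}\sum_{\Nm\fp\le N}(\Psi_j\Psi_k)(\Frob_\fp)\,
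 \frac{\log\Nm\fp}{\Nm\fp}=O_\Delta(\theta\log N)+o(\log N).
\]
The dash means that we omit the primes of $F$ above $S$ and those dividing
one of the $R$ products $r_i\cdots r_{i+\kappa}$. There are $O(\log N)$ of
these, and omitting them has an effect of $o(\log N)$. It follows that
\[
 \sideset{}{'}\sum_{\Nm\fp\le N}
 \Bigl(\frac1R\sum_{k=1}^R\Psi_k(\Frob_\fp)\Bigr)^2\frac{\log\Nm\fp}{\Nm\fp}
 \le\Bigl(\frac1R+O_\Delta(\theta)+o(1)\Bigr)\log N .
\]
By Lemma~\ref{lem:frob}, the primes below $\cP_\sigma$ alone contribute at
least $(\eta/\Delta^2-o(1))\log N$ to the left hand side. This is a
contradiction if $\theta$ is small enough in terms of $\eta$ and $\Delta$.
\end{proof}

We can now replace the factor $d$ in \eqref{eq:trivial} by $1$.

\begin{prop}\label{prop:upper}
There is a set $I$ of $(1-o(1))N$ plain indices such that, uniformly for
$1\le y\le z\le N$,
\[
 \sum_{i\in I}\ \sum_{p\mid r_i,\ y<p\le z}\log p
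 \le N\log(z/y)+o(N\log N).
\]
\end{prop}

\begin{proof}
Fix $\eta>0$. By \eqref{eq:trivial} we can choose $A_0$ so that the set $I$ of
Lemma~\ref{lem:stable} has at least $(1-\eta)N$ elements for large $N$. Let
$H\subset G$ be generated by the $\sigma$ for which $\cP_\sigma$ has weight at
least $\eta\log N$. Let $\cE$ be the union of $S$ and the corresponding sets
$\cE_\sigma$. For $i\in I$, the primes in $\cQ_i$ not above $\cE$ form an
$H$-stable set.

For each pair $(i,p)$ in the sum, choose $\fP\mid p$ with $\ord_\fP(\xi+i)>0$.
We sort the pairs by the first of the following conditions that applies.
\begin{enumerate}
\item $p\in\cE$. Each $p$ occurs for at most $2dN/p$ indices, so the
contribution is $O_d(\eta N\log N)$.
\item $\ord_\fP(\xi+i)\ge2$. For each $\fP$ this confines $i$ to one class
modulo $p^2$. The contribution is $O_d(N)$.
\item The Frobenius $\sigma$ of $\fP$ is not in $H$. Then $\fP\in\cP_\sigma$,
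a set of weight less than $\eta\log N$. The contribution is at most
$2d\eta N\log N$.
\item The Frobenius of $\fP$ is in $H$. Then the prime $\fp$ of the fixed
field $K^H$ below $\fP$ has degree one. Also $\fP\in\cQ_i$, so all primes of
$K$ above $\fp$ lie in $\cQ_i$. Hence the indices that lead to a given $\fp$
lie in one class modulo $p$. By Mertens's theorem for $K^H$, the contribution
is at most $N\log(z/y)+O_K(N)$.
\end{enumerate}
The proposition follows on letting $\eta$ tend to $0$ sufficiently slowly.
\end{proof}

\section{Proving the existence of marked indices}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:assume} and put $\eta=\varepsilon/100$. Let $I$ be as in
Proposition~\ref{prop:upper}; we may remove $o(N)$ indices from it at will. By
Proposition~\ref{prop:lower} we can arrange that $\log r_i\ge(1-o(1))\log N$
for all $i\in I$. Since $\sum_{i\in I}\log r_i\le(1+o(1))N\log N$, we can also
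arrange that $r_i\le N^{1+\eta}$ for all $i\in I$.

The sum $\sum_{i\in I}\log r_i$ is at least $(1-o(1))N\log N$. By
Proposition~\ref{prop:upper}, the primes outside $(N^{3\eta},N^{4\eta}]$
contribute at most $(1-\eta+o(1))N\log N$ to it. So for at least $\eta N/3$
indices $i\in I$, the number $r_i$ has a prime factor $p_i$ in this interval.
For these indices, $m_i=r_i/p_i$ satisfies
\[ N^{1-5\eta}\le m_i\le N^{1-2\eta}. \]
There are at most $N^{1-2\eta+o(1)}$ possibilities for $m_i$ together with the
$m_i$-label of $i$. We can therefore form $\gg N$ disjoint groups of six
indices such that, within each group, $m=m_i$ and the label are constant.

Each group gives a number $t$ as in \eqref{eq:point}, with
$0=s_0<\dots<s_5\le N^{5\eta}$ and $w\le N^{24\eta}$. By Lemma~\ref{lem:six},
at most $N^{49\eta+o(1)}$ values of $t$ can arise. So for large $N$, one value
$t$ comes from more than $N^{1-50\eta}+1$ groups. The corresponding pairs
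$(m,i_0)$ are distinct integer points of $[1,N]^2$ that satisfy
$\xi+i_0=tm$. Hence $t$ and $\xi$ are rational. Write $t=u/v$ in lowest terms
with $v>0$. The points differ by multiples of $(v,u)$, so
$|u|,v\le N^{50\eta}$. From $\xi=(um-vi_0)/v$ we get
$h_N(\xi)\le50\eta\log N+\log2$, which contradicts \eqref{eq:assume}.
\end{proof}

\section{Applications to Erd\H{o}s--Selfridge curves}\label{sec:ES}

From here on, $K$ is again an arbitrary number field.

\begin{theorem}\label{thm:ES}
Let $e\ge2$ and $N\ge N_0(K,e)$. Suppose that $x\in K$ satisfies one of the
following conditions.
\begin{enumerate}
\item $(x+1)\cdots(x+N)$ is a non-zero $e$-th power in $K$.
\item $x=u/v$, where $u,v\in\mathcal{O}_K$ generate the unit ideal and
$(u+v)(u+2v)\cdots(u+Nv)$ is a non-zero $e$-th power in $K$.
\end{enumerate}
Then $e=2$, $x\in\frac12+\ZZ$ and $-N<x<-1$.
\end{theorem}

\begin{proof}
In both cases, $e$ divides the order of $\prod_i(x+i)$ at each prime where $x$
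is integral. Take $\xi=x$ and a prime $\ell\mid e$. Then no index is marked.
Theorem~\ref{thm:main} gives $h_N(x)<\frac1{100}\log N$, and then
Lemma~\ref{lem:elem} gives $h_N(x)\le C$. So $x=a/b\in\QQ$ with $b=O(1)$ and
$a=O(N)$.

For large $N$, a prime $p>N/2$ is unramified in $K$ and does not divide $b$,
and $p^2$ exceeds every $|a+ib|$. So the number of terms $a+ib$ divisible by
$p$ is a multiple of $e$. A prime in $(N/2,N]$ divides one or two terms.
Hence $e=2$.

If $b=1$, then the terms have absolute values $k+1,\dots,k+N$ with
$0\le k=O(N)$. By the prime number theorem there is a prime in $(k+N/2,k+N]$.
It divides exactly one term, which is impossible.

Suppose that $b\ge3$, or that $b=2$ and all terms have the same sign. Then the
largest absolute value $M$ of a term satisfies $3(N-1)/2\le M=O(N)$. Every
integer in $[M-N/3,M]$ congruent to $M$ modulo $b$ is the absolute value of a
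term. By the prime number theorem for arithmetic progressions, one of these
integers is prime. It exceeds $N$, so it divides exactly one term, which is
again impossible. Thus $b=2$ and both signs occur.
\end{proof}

\begin{remark}
The exception does occur: if $4\mid N$ and $x=-(N+1)/2$, then the factors
pair off and their product is a square. Theorem~\ref{thm:main} also allows
factors to be omitted. If $x\in K\setminus\QQ$ and fewer than $cN$ factors are
deleted from \eqref{eq:ES}, then the remaining product is not an $e$-th power,
even after multiplication by a number supported on the small primes.
\end{remark}

Our threshold depends on $e$, both through Lemma~\ref{lem:six} and through the
cover $Z$. Over $\QQ$, Xu removes this dependence by means of level lowering
and the theorem of Darmon and Merel on three powers in arithmetic progression.
We have no substitute for these over a general field.

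\begin{question}
Can $N_0$ in Theorem~\ref{thm:ES} be chosen independently of $e$?
\end{question}

\section{Applications to fields generated by fibres}\label{sec:fibres}

Let $X$ be a smooth projective geometrically irreducible curve over $K$, and
let $\pi:X\to\PP^1$ be a morphism over $K$ of degree $\nu\ge2$, with geometric
monodromy group $\Gamma$. Let $s\ge1$ be the number of finite branch points.
For $x\in K$ we put $h=\max_\alpha h_N(x-\alpha)$, where $\alpha$ runs through
these points.

\begin{theorem}\label{thm:fibres}
Let $N\ge N_0(K,\pi)$ and $x\in K$. Choose any points $P_i\in X(\overline K)$
with $\pi(P_i)=x+i$. Then
\[
 \log[K(P_1,\dots,P_N):K]\asymp
 \begin{cases}
  N&\text{if $\Gamma$ is not abelian},\\[2pt]
  N\min\Bigl\{1,\dfrac{1+h}{\log N}\Bigr\}&\text{if $\Gamma$ is abelian}.
 \end{cases}
\]
The implied constants depend only on $K$ and $\pi$.
\end{theorem}

\begin{proof}
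Write $D$ for the left hand side. Clearly $D\le N\log\nu$. A fixed finite
extension of $K$ changes $D$ by $O(1)$. So we may assume that the branch points
are $K$-rational and that the Galois closure of $\pi$ over $K$ is geometrically
connected. We ignore the at most $s$ indices for which $x+i$ is a branch point.
For the others, let $\rho_i:G_K\to\Gamma$ be the specialization at $x+i$.

The lower bounds use the ramification argument of \cite{DZ1}, in the following
form. Let $J$ be a set of indices. Suppose that for each $i\in J$ there is a
subgroup $U_i\subset G_K$ that moves $P_i$, and that moves at most $k$ of the
points $P_j$ with $j\in J$. Choose an index $i$, delete all indices whose
points are moved by $U_i$, and repeat. No chosen point is defined over the
field generated by the later ones. Hence
\begin{equation}\label{eq:degree}
 D\ge(\log2)\,\#J/k.
\end{equation}
A normal subgroup $U$ with $\rho_i(U)\ne1$ moves $P_i$ in each of two cases.
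One is that $\rho_i$ is surjective, since $\Gamma$ acts faithfully and
transitively on the fibre. By Lemma~\ref{lem:thin}, this holds for all but
$o(N)$ indices. The other is that $\Gamma$ is abelian, since it then acts
freely.

\emph{Suppose that $h\ge\frac1{100}\log N$.} Choose $\alpha$ at which the
maximum is attained, and a prime $\ell$ dividing the order of $\gamma_\alpha$.
Theorem~\ref{thm:main} for $\xi=x-\alpha$ gives $cN$ marked indices. If $i$ is
marked by the large prime $\fp$, let $U_i$ be generated by the inertia groups
above $\fp$. By Theorem~\ref{thm:beck}, $\rho_i(U_i)\ne1$. Since $x$ is
integral at $\fp$, at most $s$ of the $\rho_j$ ramify at $\fp$. So
\eqref{eq:degree} gives $D\gg N$.

In the remaining cases $h<\frac1{100}\log N$. Then each $x+i-\alpha$ is
rational, with denominator at most $N^{0.01}$ and numerator at most
$2N^{1.01}$ in absolute value. Counted with multiplicity, the numerator has at
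most one prime factor $p>N^{0.51}$. Let $V_p$ be generated by the inertia
groups above such a prime. The indices $j$ with $\rho_j(V_p)\ne1$ lie in at
most $s$ classes modulo $p$.

\emph{Suppose that $\Gamma$ is not abelian.} It is generated by suitable
$\gamma_\alpha$, one for each finite branch point. So two of these, say
$\gamma_\alpha$ and $\gamma_{\alpha'}$, do not commute. The number of indices
for which $x+i-\alpha$ has a prime factor $p\in(N^{0.51},N]$ is
$(\log(1/0.51)+o(1))N>0.67N$. The same holds for $\alpha'$, with a prime $p'$.
So for at least $N/3$ indices both primes exist and $\rho_i$ is surjective.
Take $U_i=[V_p,V_{p'}]$. The normal subgroups $\rho_i(V_p)$ and
$\rho_i(V_{p'})$ of $\Gamma$ contain $\gamma_\alpha$ and $\gamma_{\alpha'}$
respectively, so $\rho_i(U_i)\ne1$. If $\rho_j(U_i)\ne1$, then $\rho_j$
ramifies above both $p$ and $p'$. For large $N$ we have $p\ne p'$, because
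$\alpha-\alpha'$ is fixed. Since $pp'>N$, there are at most $s^2$ such $j$.
Again $D\gg N$.

\emph{Suppose that $\Gamma$ is abelian.} Choose $\alpha$ and $\ell$ as in the
first case. The same argument, with Lemma~\ref{lem:elem} in place of
Theorem~\ref{thm:main}, gives $D\gg(h-C)N/\log N$. Moreover, each prime
$p\in(N/4,N/2]$ occurs in some non-zero $x+i-\alpha$, and different primes
give different indices. Taking $U_i=V_p$ and $k=4s$ in \eqref{eq:degree} gives
$D\gg N/\log N$. Together these yield the lower bound.

For the upper bound, we use Kummer theory. After a fixed extension of $K$,
the field $K(X)$ lies in the field obtained from $K(t)$ by adjoining the
$\nu$-th roots of all $t-\alpha$. So the $P_i$ are defined over the field
generated over $K$ by the $\nu$-th roots of $-1$ and of the rational primes
that occur in the numbers $x+i-\alpha$. There are $O(N/\log N)$ primes up to
$N$, and by Lemma~\ref{lem:elem} only $O((1+h)N/\log N)$ larger ones occur.
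\end{proof}

For $K=\QQ$ and $x=0$, an irrational branch point gives $h=\infty$, so
Theorem~\ref{thm:fibres} contains Schinzel's conjecture as stated in
\cite[Conjecture~1.5]{BL}. It also shows that the covers excluded there are
exceptional only for $x$ of small height. For every cover, the degree is
exponential in $N$ as soon as $x$ is an integer with
$|x|\ge N^{1+\varepsilon}$, for fixed $\varepsilon>0$.

\end{document}
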